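\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\introhead}[1]{\par\medskip\noindent\textsc{#1.}\ }
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Super-quadratic quantum speedups without structure}
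\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Turturean's proof of the Aaronson--Ambainis conjecture, a quantum algorithm that makes $T$
queries can be simulated on most inputs with $\mathrm{poly}(T)$ classical queries. Grover's
algorithm shows that the polynomial must be at least quadratic. We prove that a quadratic polynomial
is not enough. There are total Boolean functions that a quantum algorithm computes on $99\%$ of all
inputs with $O(T)$ queries and $O(T\log T)$ gates, while every classical algorithm with
$o(T^{2+c})$ queries is right on only a $\frac12+o(1)$ fraction of the inputs. Here $c>0$ is an
absolute constant, very small in our proof. We also show that $O(T^{5})$ classical queries always
suffice for the simulation. Thus Grover's speedup is not the largest possible one for decision
problems on uniformly random inputs.
\end{abstract}

\maketitle

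\section{Introduction}\label{sec:intro}

How far can a quantum algorithm outperform a classical one on a yes-or-no question about a string of
fair coin flips? Such an input carries no promise and no planted pattern. Grover's algorithm
\cite{Gro} gives a quadratic advantage here, and for search itself this cannot be improved
\cite{BBBV}.

Aaronson and Ambainis \cite{AA14} conjectured that the advantage on random inputs is never more than
polynomial, and Turturean \cite{Tur} has now proved it. This leaves the question of which polynomial
is the true one. The simplest answer would be that without structure there is nothing better than
Grover's square root. To our knowledge, every previously known example is consistent with that
answer. In this paper we show that it is wrong.

\subsection{The question}\label{subsec:question}

Call a real number $e$ \emph{admissible} if for all $\eps,\delta\in(0,1)$ there is a constant $C$
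with the following property. For every quantum algorithm that makes $T\ge1$ queries to a string of
any length, some decision tree of depth at most $CT^{e}$ approximates its acceptance probability to
within $\eps$ on at least a $1-\delta$ fraction of the strings. The \emph{simulation exponent}
$e^{*}$ is the infimum of the admissible numbers.

Grover's algorithm, applied to the tribes function, gives $e^{*}\ge2$. The simulation in \cite{Tur}
has exponent $8$. Huffstutler, Miloschewsky and Podder \cite{HMP} obtained the exponent $6$, in an
equivalent formulation for partial functions. The question is whether $e^{*}=2$.

\subsection{Results}\label{subsec:results}

Let $Q_n=\{-1,1\}^{n}$, with the uniform measure. A function $Q_n\to\{-1,1\}$ is \emph{balanced} if
its mean is $0$.

\begin{theorem}[Main theorem]\label{thm:main}
There are absolute constants $c>0$ and $A\ge2$, and for every $h\ge1$ a balanced total function
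$F_h\colon Q_{n_h}\to\{-1,1\}$, such that the following holds with $T=A^{h}$.
\begin{itemize}
\item[\textup{(a)}] For every $\delta\in(0,1)$, a quantum algorithm with at most $4T/\delta$ queries
and $O((T/\delta)\log(T/\delta))$ two-qubit gates outputs $F_h(x)$ with probability at least
$1-\delta$ on a uniformly random $x$.
\item[\textup{(b)}] Every randomized classical algorithm that makes $q$ queries in expectation on a
uniformly random $x$ outputs $F_h(x)$ with probability at most
\[
   \frac12+\frac{q}{2\,T^{2+c}} .
\]
\end{itemize}
\end{theorem}

\introhead{Remarks on Theorem~\ref{thm:main}}The function $F_h$ is explicit: it is the read-once
formula of depth $h$ built from one fixed gate.

The proof gives $c=2^{-47}$. The theorem therefore settles whether the quadratic bound holds, but it
does not give a speedup of practical size, and it does not determine $e^{*}$.

\begin{theorem}[Simulation with exponent $5$]\label{thm:upper}
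Let $T\ge1$ and $\eps,\delta\in(0,1)$. The acceptance probability of a quantum algorithm with $T$
queries can be approximated to within $\eps$, on at least a $1-\delta$ fraction of the inputs, by a
decision tree of depth $\lceil384\pi^{4}\,T^{5}\eps^{-3}\delta^{-3/2}\rceil$.
\end{theorem}

Theorem~\ref{thm:upper} is a short deduction from an inequality of \cite{Tur}. We include it to
bound $e^{*}$ from the other side.

\begin{corollary}\label{cor:exponent}
The simulation exponent satisfies $2<e^{*}\le5$.
\end{corollary}

\subsection{Motivation and consequences}\label{subsec:motivation}

A uniformly random input is a random oracle. So Theorem~\ref{thm:main} gives a super-quadratic
speedup for a decision problem relative to a random oracle. By the gate count in (a), the speedup
holds for running time as well as for queries.

It is a common rule of thumb that a quantum attack on a generic problem costs at least the square
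root of the best classical attack. Yamakawa and Zhandry \cite{YZ} refuted this rule for search
problems, by an exponential margin. Their problem has many solutions, and \cite{Tur} excludes such a
margin when the answer is one bit. Theorem~\ref{thm:main} shows that the rule fails even for one bit.

Acceptance probabilities of $T$-query algorithms are bounded polynomials of degree at most $2T$
\cite{BBCMW}. Hence there are bounded polynomials of degree $d$ that no decision tree of depth
$d^{2}\,\mathrm{polylog}(d)$ approximates on most inputs.

\subsection{Earlier work}\label{subsec:earlier}

\emph{Total functions in the worst case.} When an algorithm must be right on every input,
super-quadratic separations are known. The first were found by Ambainis et al.\ \cite{ABB} against
deterministic algorithms, and by Aaronson, Ben-David and Kothari \cite{ABK} against randomized ones.
The randomized exponent was raised to $3-o(1)$ in \cite{BS,SSW}, and recently to $4-o(1)$ in
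\cite{OAI}, which matches the upper bound of \cite{ABKRT}. These results concern specially chosen
hard inputs and give no lower bound for the uniform distribution.

\medskip
\emph{Expected cost.} Ambainis and de Wolf \cite{AdW} used Simon's problem \cite{Sim} to obtain an
exponential gap in the \emph{expected} number of queries under the uniform distribution. There too
the algorithms must be right on every input. Their function is almost constant, so it is trivial
once a small fraction of errors is allowed. We do use their observation that a quantum algorithm can
quickly confirm that a random string is not periodic.

\medskip
\emph{Restricted algorithms.} Escudero Guti\'errez, Saucedo and Palazuelos \cite{ESP} proved that
$O(T^{2})$ classical queries suffice to approximate, on most inputs, the amplitudes of algorithms
that query $T$ disjoint blocks once each. Theorem~\ref{thm:main} shows that this quadratic bound
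does not extend to all algorithms.

\medskip
\emph{Tools.} Iterating a fixed gate to turn a constant-factor gap into a polynomial one is a
standard device; see for instance \cite{Amb06}. The simulation in Section~\ref{sec:classical} is the
online simulation of decision trees of Ben-David, Blais, G\"o\"os and Maystre \cite{BBGM}. The vector
systems of Section~\ref{sec:notation} are solutions of the dual adversary bound \cite{Rei}. We turn
them into algorithms by the method of Belovs, Jeffery and Yolcu \cite{BY,BJY}. The search step in our
gate is in the spirit of Ambainis's search with variable times \cite{Amb10}. We prove all of these
tools in the form that we need, and the proof of Theorem~\ref{thm:main} does not use \cite{Tur}.

\subsection{Overview of the proof}\label{subsec:overview}

The idea is to let periodic strings occur by chance, and to arrange that the price of waiting for
them does not affect the comparison with a quadratic speedup. We attach two numbers to a function.
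It is \emph{$R$-hard} if a classical algorithm gains bias at most $1/R$ per query. It has
\emph{weight at most $A$} if it has a dual adversary solution whose size is at most $A$ on average.
The proof has three links.

\medskip\noindent\emph{Link 1: one gate beats the square \textup{(Section~\ref{sec:gate})}.}
A random string of length $N=2^{k}$ has a period, in Simon's sense, with a tiny probability $p$. We
ask whether one of about $1/p$ independent strings has a period. Both answers occur with probability
about $\frac12$.

A classical algorithm needs about $\sqrt N$ queries to rule out a single string, and so about
$\sqrt N/p$ in total. A quantum algorithm rules out a typical string with $O(k)$ queries, and it
searches over the strings with a quadratic saving. This gives
\[
   R\approx\frac{\sqrt N}{p},\qquad A\approx\frac{k}{\sqrt p},\qquad
   \frac{R}{A^{2}}\approx\frac{2^{k/2}}{k^{2}} .
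\]
The probability $p$ cancels from the ratio. For $k=48$ we obtain a balanced gate $B$ with
$R\ge2A^{2}$.

\medskip\noindent\emph{Link 2: hardness multiplies \textup{(Section~\ref{sec:classical})}.}
The gain in Link~1 is at most logarithmic in $A$, however large $k$ is. To make it polynomial we fix
$k$ and iterate the gate. Since $B$ is balanced, every copy of $B$ in the formula again receives a
uniformly random input. We show that hardness is multiplicative with no loss, so that the formula of
depth $h$ is $R^{h}$-hard.

\medskip\noindent\emph{Link 3: weight multiplies \textup{(Section~\ref{sec:quantum})}.}
The same formula is computed on most inputs with $O(A^{h})$ quantum queries, with a constant that
does not depend on $h$. Since $R^{h}\ge2^{h}(A^{h})^{2}$, Theorem~\ref{thm:main} follows.

\section{Notation and definitions}\label{sec:notation}

\subsection{The cube and decision trees}

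Expectations are over a uniformly random input unless we say otherwise. For $x,y\in Q_n$ let
$\Delta(x,y)=\{j:x_j\ne y_j\}$. For $f$ on $Q_m$ and $g\colon Q_n\to\{-1,1\}$, the composition is
\[
   (f\circ g)(x^{(1)},\dots,x^{(m)})=f\bigl(g(x^{(1)}),\dots,g(x^{(m)})\bigr).
\]
The strings $x^{(i)}\in Q_n$ are the \emph{blocks} of the input.

A decision tree $\cT$ is deterministic and never repeats a query. We identify each node with the
subcube of inputs that reach it. We write $\lambda$ for the leaf reached by the random input, and
$\cost(\cT)$ for the expected number of queries. If the input is divided into blocks, then
$\cost_i(\cT)$ is the expected number of queries to block $i$. Every leaf is a product of subcubes,
one in each block, so the blocks are independent given $\lambda$.

A quantum query applies the operator $O_x=\Pi_0+\sum_{j=1}^{n}x_j\Pi_j$. Here $\Pi_j$ projects onto
the states in which the index register holds $j$, and the index $0$ allows controlled queries.

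\subsection{Hardness}

\begin{definition}\label{def:hard}
A function $f\colon Q_n\to\R$ is \emph{$R$-hard} if every decision tree $\cT$ satisfies
\[
   \E\bigl\lvert\,\E[f\mid\lambda]-\E f\,\bigr\rvert\;\le\;\frac{\cost(\cT)}{R}.
\]
\end{definition}

For example, the function $x\mapsto x$ on $Q_1$ is $1$-hard.

\begin{lemma}\label{lem:block}
Let $g$ be $R$-hard, and let $\cT$ be a decision tree whose input contains a block $x^{(i)}$ in the
domain of $g$. Then
$\E\lvert\E[g(x^{(i)})\mid\lambda]-\E g\rvert\le\cost_i(\cT)/R$.
\end{lemma}

\begin{proof}
Fix all bits outside block $i$. Then $\cT$ induces a decision tree on $x^{(i)}$, whose leaf is the
$i$th factor of $\lambda$. The mean of $g$ on this factor is $\E[g(x^{(i)})\mid\lambda]$. Apply
Definition~\ref{def:hard} to the induced tree and average over the fixed bits.
\end{proof}

\subsection{Vector systems}

\begin{definition}\label{def:system}
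Let $f$ be a function on $Q_n$ that takes exactly two values. A \emph{system} for $f$ is a family of
vectors $u_{x,j}$, for $x\in Q_n$ and $j\in[n]$, in a finite-dimensional real inner product space,
such that
\[
   \sum_{j\in\Delta(x,y)}\ip{u_{x,j}}{u_{y,j}}=1\qquad\text{whenever }f(x)\ne f(y).
\]
Put $w(x)=\sum_j\norm{u_{x,j}}^{2}$. We say that $f$ has \emph{weight at most $A$} if it has a system
with $\E[w\mid f=b]\le A$ for both values $b$ of $f$.
\end{definition}

The equations must hold for all pairs of inputs, but $w$ only has to be small on average.

\section{A gate that beats the square}\label{sec:gate}

This section proves the following statement. We first study the property of having a period, on the
classical side and on the quantum side. We then search for it among many blocks, and finally we make
the answer exactly balanced.

\begin{theorem}[The gate]\label{thm:gate}
There are a balanced function $B\colon Q_m\to\{-1,1\}$ and numbers $A\ge2$ and $R\ge A^{2+c}$, where
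$c=2^{-47}$, such that $B$ is $R$-hard and has weight at most $A$.
\end{theorem}

Throughout the section $k=48$ and $N=2^{k}$, and the coordinates of $Q_N$ are indexed by $\F_2^{k}$.
For $s\in\F_2^{k}\setminus\{0\}$ let
\[
   V_s=\{x\in Q_N:\ x_{j+s}=x_j\text{ for all }j\}.
\]
A string is \emph{periodic} if it lies in some $V_s$. Let $g\colon Q_N\to\{0,1\}$ be the indicator of
the periodic strings, and let $p=\E g$. We have $\abs{V_s}=2^{N/2}$, and
$\abs{V_s\cap V_{s'}}=2^{N/4}$ for $s\ne s'$. In particular
\begin{equation}\label{eq:p}
   2^{-N/2}\;\le\;p\;\le\;p_0:=(N-1)\,2^{-N/2}\;\le\;\frac1{\sqrt N}.
\end{equation}

\subsection{Periodicity is classically hard}

\begin{lemma}\label{lem:ghard}
The function $g$ is $\sqrt N/(2p)$-hard.
\end{lemma}

\begin{proof}
\emph{Step 1: one subcube.} We show that every subcube $C$ with $d$ fixed coordinates satisfies
\begin{equation}\label{eq:subcube}
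   \E[g\mid C]\;\ge\;p\,\bigl(1-d/\sqrt N\bigr).
\end{equation}
This is clear for $d=0$ and for $d>\sqrt N$. Let $1\le d\le\sqrt N$.

At least $N-1-\binom d2$ non-zero vectors $s$ are not the sum of two fixed coordinates. For such an
$s$ the fixed coordinates lie in distinct pairs $\{j,j+s\}$, so $\abs{V_s\cap C}=2^{N/2-d}$. By the
Bonferroni inequality, the number of periodic strings in $C$ is at least
\[
   \Bigl(N-1-\binom d2\Bigr)2^{N/2-d}-\binom{N-1}{2}2^{N/4}.
\]
Dividing by $\abs C=2^{N-d}$ gives
\[
   \E[g\mid C]\;\ge\;p_0\Bigl(1-\frac{d(d-1)}{2(N-1)}-N\,2^{\,d-N/4}\Bigr).
\]
The first subtracted term is at most $d^{2}/(2N)\le d/(2\sqrt N)$. The second is at most
$N2^{\sqrt N-N/4}\le1/(2\sqrt N)$. Since $p_0\ge p$, this proves \eqref{eq:subcube}.

\smallskip
\emph{Step 2: a tree.} The random variable $p-\E[g\mid\lambda]$ has mean zero, so its mean absolute
value is twice the mean of its positive part. By \eqref{eq:subcube} the latter is at most
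$p\cdot\cost(\cT)/\sqrt N$.
\end{proof}

\subsection{Periodicity has a light system}

The system in the next lemma comes from Simon's test: take $t$ Fourier samples of the string and
check whether they span $\F_2^{k}$.

\begin{lemma}\label{lem:gsystem}
Let $t=3k$. The function $g$ has a system with $w(y)=t$ for every periodic $y$, and with
$\E[w\mid g=0]\le16t$.
\end{lemma}

\begin{proof}
For $x\in Q_N$ put $\psi_x=x/\sqrt N\in\R^{N}$ and $\Psi_x=\psi_x^{\otimes t}$. The vectors
$\chi_\xi=\bigl((-1)^{\xi\cdot j}/\sqrt N\bigr)_j$, for $\xi\in\F_2^{k}$, form an orthonormal basis
of $\R^{N}$. Let $\hat x(\xi)=\ip{\chi_\xi}{\psi_x}$. Let $\Pi$ be the orthogonal projection onto the
span of those $\chi_{\xi_1}\otimes\dots\otimes\chi_{\xi_t}$ for which $\xi_1,\dots,\xi_t$ span
$\F_2^{k}$. Then
\[
   r(x):=\norm{\Pi\Psi_x}^{2}
\]
is the probability that $t$ independent samples from the distribution $\hat x(\xi)^{2}$ span
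$\F_2^{k}$.

\smallskip
\emph{Step 1: the size of $r(x)$.} For $s\ne0$, one sample is orthogonal to $s$ with probability
$(1+\alpha_x(s))/2$, where $\alpha_x(s)=N^{-1}\sum_jx_jx_{j+s}$. This probability is $1$ exactly when
$x\in V_s$. Hence $r(y)=0$ for periodic $y$.

If $x$ is not periodic, then the support of $\hat x$ contains a basis of $\F_2^{k}$. Every
$\hat x(\xi)$ is an integer multiple of $1/N$. The first $k$ samples are therefore this basis with
probability at least $N^{-2k}$, and so $r(x)\ge N^{-2k}$.

Call $x$ \emph{typical} if $\alpha_x(s)\le\frac12$ for all $s\ne0$. For typical $x$ a union bound over
$s$ gives $1-r(x)\le N(3/4)^{3k}=(27/32)^{k}\le\frac12$. For a random $x$, the number $\alpha_x(s)$ is
the average of $N/2$ independent uniform signs. By Hoeffding's inequality, $x$ fails to be typical
with probability at most $Ne^{-N/16}$. Altogether
\begin{equation}\label{eq:r}
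   2^{-N}\sum_{x:\,g(x)=0}\frac1{r(x)}\;\le\;2+N^{2k+1}e^{-N/16}\;\le\;3 .
\end{equation}

\smallskip
\emph{Step 2: the vectors.} Let $x$ be non-periodic and put $\Phi_x=\Pi\Psi_x/r(x)$. Then
$\norm{\Phi_x}^{2}=1/r(x)$ and $\ip{\Phi_x}{\Psi_x}=1$, while $\ip{\Phi_x}{\Psi_y}=0$ for every
periodic $y$. For $1\le i\le t$ and a coordinate $j$, define
$\Phi_x^{i,j}\in(\R^{N})^{\otimes(i-1)}$ by
\[
   \ip{\Phi_x^{i,j}}{a}=\ip{\Phi_x}{a\otimes e_j\otimes\psi_x^{\otimes(t-i)}}\qquad\text{for all }a,
\]
where $e_j$ is the standard basis vector. Since $\psi_x$ is a unit vector,
$\sum_j\norm{\Phi_x^{i,j}}^{2}\le\norm{\Phi_x}^{2}$ for each $i$. For non-periodic $x$ and periodic
$y$ put
\[
   u_{x,j}=2x_j\bigoplus_{i=1}^{t}\Phi_x^{i,j},\qquad
   u_{y,j}=\frac1{\sqrt N}\bigoplus_{i=1}^{t}\psi_y^{\otimes(i-1)} .
\]

\smallskip
\emph{Step 3: the equations and the weights.} We have
\[
   \Psi_x-\Psi_y=\sum_{i=1}^{t}\psi_y^{\otimes(i-1)}\otimes(\psi_x-\psi_y)\otimes\psi_x^{\otimes(t-i)},
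   \qquad \psi_x-\psi_y=\sum_{j\in\Delta(x,y)}\frac{2x_j}{\sqrt N}\,e_j .
\]
Taking the inner product of the first identity with $\Phi_x$ gives
$1=\sum_{j\in\Delta(x,y)}\ip{u_{x,j}}{u_{y,j}}$. So these vectors form a system. Its weights are
$w(y)=t$ and $w(x)\le4t/r(x)$. By \eqref{eq:r}, $\E[w\mid g=0]\le12t/(1-p)\le16t$.
\end{proof}

\subsection{Searching for a periodic block}

Let $M$ be the least integer with $(1-p)^{M}\le\frac12$. Then $M\le1+(\ln2)/p\le1/p$. For an input
$X=(x^{(1)},\dots,x^{(M)})$ with blocks in $Q_N$, let
\[
   G(X)=2\prod_{i=1}^{M}\bigl(1-g(x^{(i)})\bigr)-1 .
\]
Thus $G(X)=-1$ exactly when some block is periodic. By the choice of $M$ we have
$(1-p)/2<(1-p)^{M}\le\frac12$. So the mean $\mu=\E G$ satisfies $\abs\mu\le p$. Put
\[
   R=\frac{\sqrt N}{4p}.
\]

\begin{lemma}\label{lem:G}
The function $G$ is $R$-hard and has weight at most $12k\sqrt M$.
\end{lemma}

\begin{proof}
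\emph{Hardness.} Let $g_i=\E[g(x^{(i)})\mid\lambda]\in[0,1]$. The blocks are independent given
$\lambda$, so
\[
   \bigl\lvert\E[G\mid\lambda]-\mu\bigr\rvert
   =2\,\Bigl\lvert\prod_{i}(1-g_i)-(1-p)^{M}\Bigr\rvert\;\le\;2\sum_{i}\abs{g_i-p}.
\]
By Lemmas~\ref{lem:block} and~\ref{lem:ghard}, the mean of the right-hand side is at most
$(4p/\sqrt N)\sum_i\cost_i(\cT)=\cost(\cT)/R$.

\smallskip
\emph{Weight.} Take the system $u$ of Lemma~\ref{lem:gsystem} and let $\gamma^{2}=4\sqrt M$. If no
block of $X$ is periodic, give the $j$th coordinate of block $i$ the vector
$\gamma^{-1}u_{x^{(i)},j}$, for all $i$ and $j$. If some block is periodic, let $i$ be the first one.
Give its $j$th coordinate the vector $\gamma\,u_{x^{(i)},j}$, and give all coordinates of the other
blocks the zero vector.

For one input of each kind, only this block $i$ contributes to the sum in
Definition~\ref{def:system}, and it contributes $1$. The weight is $\gamma^{2}t$ when $G=-1$. Given
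$G=1$, each block is a uniformly random non-periodic string, so the mean weight is at most
$16tM/\gamma^{2}$. Both numbers equal $4t\sqrt M=12k\sqrt M$.
\end{proof}

\subsection{Balancing}

The gate takes two inputs $X,X'$ of $G$ and one further bit $z$:
\[
   B(X,X',z)=G(X)\,G(X')\,z .
\]
The bit $z$ makes $B$ exactly balanced. The second copy of $G$ ensures that reading $z$ alone gives
only the bias $\mu^{2}$.

\begin{proof}[Proof of Theorem~\ref{thm:gate}]
\emph{Step 1: hardness.} Let $a=\E[G(X)\mid\lambda]$ and $a'=\E[G(X')\mid\lambda]$. If $z$ is not
queried on the way to $\lambda$, then $\E[B\mid\lambda]=0$. Otherwise
\[
   \bigl\lvert\E[B\mid\lambda]\bigr\rvert=\abs{aa'}\;\le\;\mu^{2}+\abs{a-\mu}+\abs{a'-\mu}.
\]
By \eqref{eq:p} we have $\mu^{2}\le p^{2}\le1/R$. So the mean contribution of the first term is at
most $\Pr[z\text{ is queried}]/R$. By Lemmas~\ref{lem:block} and~\ref{lem:G}, the means of the other
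two terms are at most the expected numbers of queries to $X$ and to $X'$, divided by $R$. Hence $B$ is
$R$-hard.

\smallskip
\emph{Step 2: weight.} Write $(b_1,b_2,b_3)=(G(X),G(X'),z)$, so that $B=b_1b_2b_3$. For the first two
parts of the input take the system of Lemma~\ref{lem:G}, and for the third take the scalar $1$.
Tensor each vector of part $l$ with a unit vector labelled by $(b_1,\dots,b_{l-1},\,b_lB)$, where
distinct labels give orthogonal vectors.

Consider two inputs with different values of $B$. Their labels in part $l$ agree exactly when $l$ is
the first index at which their triples $(b_1,b_2,b_3)$ differ. That part contributes $1$ and the
others contribute $0$, so we have a system for $B$. Given the value of $B$, the strings $X$ and $X'$
are still uniform. Hence $B$ has weight at most
\[
   24k\sqrt M+1\;\le\;A:=\frac{25k}{\sqrt p}.
\]

\smallskip
\emph{Step 3: the comparison.} With $k=48$,
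\[
   \frac{R}{A^{2}}=\frac{\sqrt N}{2500\,k^{2}}=\frac{16\,777\,216}{5\,760\,000}>2 .
\]
By \eqref{eq:p}, $2\le A\le1200\cdot2^{N/4}\le2^{N/2}$. So $2\ge A^{2/N}$, and $R\ge A^{2+c}$ with
$c=2/N=2^{-47}$.
\end{proof}

\section{Hardness under composition}\label{sec:classical}

We simulate a decision tree for $f\circ g$ by a randomized decision tree for $f$. The simulator reads
an input bit of $f$ with probability equal to the expected absolute bias that the original tree
obtains on the corresponding block. This is the method of \cite{BBGM}. It loses no constant factor.

\begin{proposition}\label{prop:compose}
Let $f\colon Q_m\to\R$ be $R$-hard, and let $g\colon Q_n\to\{-1,1\}$ be balanced and $R'$-hard. Then
$f\circ g$ is $RR'$-hard.
\end{proposition}

\begin{proof}
For a subcube $C\subseteq Q_n$ and $b\in\{-1,1\}$ put
\[
   P_b(C)=\Pr[x\in C\mid g(x)=b],\qquad \nu(C)=\min\{P_1(C),P_{-1}(C)\}.
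\]
Since $g$ is balanced, $P_b(C)=\Pr[C]\,\bigl(1+b\,\E[g\mid C]\bigr)$. Hence
\begin{equation}\label{eq:nu}
   \tfrac12\bigl(P_1(C)+P_{-1}(C)\bigr)=\Pr[C],\qquad
   \Pr[C]-\nu(C)=\Pr[C]\cdot\bigl\lvert\E[g\mid C]\bigr\rvert .
\end{equation}
If a query splits $C$ into $C^{+}$ and $C^{-}$, then $\nu(C^{+})+\nu(C^{-})\le\nu(C)$.

Let $\cT$ be a decision tree on $(Q_n)^{m}$.

\smallskip
\emph{Step 1: the simulator.} The simulator has query access to $z\in Q_m$. It walks down $\cT$ and
keeps the set $J$ of indices $i$ for which it has read $z_i$; initially $J$ is empty. Suppose that the
current node is $C_1\times\dots\times C_m$ and that $\cT$ queries a bit of block $i$, splitting $C_i$
into $C_i^{+}$ and $C_i^{-}$.
\begin{itemize}
\item[(i)] If $i\notin J$, move to $C_i^{\pm}$ with probability $\nu(C_i^{\pm})/\nu(C_i)$. With the
remaining probability, read $z_i$, add $i$ to $J$, and apply rule (ii).
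\item[(ii)] If $i\in J$, move to $C_i^{\pm}$ with probability proportional to
$P_{z_i}(C_i^{\pm})-\nu(C_i^{\pm})$.
\end{itemize}

\smallskip
\emph{Step 2: its distribution.} We claim that, for fixed $z$, the simulator arrives at the node
$C_1\times\dots\times C_m$ with the set $J$ with probability
\begin{equation}\label{eq:law}
   \prod_{i\notin J}\nu(C_i)\ \prod_{i\in J}\bigl(P_{z_i}(C_i)-\nu(C_i)\bigr).
\end{equation}
This holds at the root, because $\nu(Q_n)=P_b(Q_n)=1$.

For the inductive step, let the query be in block $i$, and fix $J\setminus\{i\}$. Only the $i$th
factor changes. By rule (i), the mass that reaches $C_i^{\pm}$ without reading $z_i$ is
$\nu(C_i^{\pm})$. The total mass to which rule (ii) is applied is
\[
   \bigl(P_{z_i}(C_i)-\nu(C_i)\bigr)+\bigl(\nu(C_i)-\nu(C_i^{+})-\nu(C_i^{-})\bigr)
   =\sum_{\pm}\bigl(P_{z_i}(C_i^{\pm})-\nu(C_i^{\pm})\bigr),
\]
and rule (ii) divides it into exactly these two terms. This proves \eqref{eq:law}. It also shows that
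a rule with a zero denominator is invoked with probability zero.

Summing \eqref{eq:law} over $J$ gives $\prod_iP_{z_i}(C_i)$. Now let $z$ be uniform. Then the pair
consisting of $z$ and the simulated leaf has the same distribution as the pair consisting of
$(g(x^{(i)}))_i$ and the true leaf $\lambda$ on a uniform input. We denote both leaves by $\lambda$.

\smallskip
\emph{Step 3: its cost.} Sum \eqref{eq:law} over the sets $J$ that contain $i$, and average over $z$.
By \eqref{eq:nu}, the probability of ending at the leaf $C_1\times\dots\times C_m$ with $i\in J$ is
$\lvert\E[g\mid C_i]\rvert\prod_l\Pr[C_l]$. So Lemma~\ref{lem:block} gives
\[
   \E\abs J=\sum_{i}\E\bigl\lvert\E[g(x^{(i)})\mid\lambda]\bigr\rvert\;\le\;\frac{\cost(\cT)}{R'} .
\]

\smallskip
\emph{Step 4: conclusion.} Let $\omega$ be the randomness of the simulator; it is independent of $z$.
For fixed $\omega$ the simulator is a decision tree on $z$. Let $\lambda'$ be its leaf. The pair
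$(\omega,\lambda')$ determines $\lambda$. By Jensen's inequality and the hardness of $f$,
\[
   \E\bigl\lvert\E[f(z)\mid\lambda]-\E f\bigr\rvert
   \;\le\;\E\bigl\lvert\E[f(z)\mid\omega,\lambda']-\E f\bigr\rvert
   \;\le\;\frac{\E\abs J}{R}\;\le\;\frac{\cost(\cT)}{RR'} .
\]
By Step~2, the left-hand side is $\E\lvert\E[f\circ g\mid\lambda]-\E[f\circ g]\rvert$.
\end{proof}

\section{Weight under composition and the proof of the main theorem}\label{sec:quantum}

For a balanced gate $B\colon Q_m\to\{-1,1\}$ let $F_0(x)=x$ on $Q_1$, and let
$F_h=B\circ F_{h-1}$ for $h\ge1$. By induction every $F_h$ is balanced. We index its input bits by
$[m]^{h}$.

Following \cite{BY,BJY}, we build an orthogonal operator that makes one query and computes $F_h$
exactly when it is supplied with a suitable auxiliary vector. We then remove the need for that
vector by repetition.

\begin{proposition}\label{prop:algorithm}
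Let $B$ be balanced and have weight at most $A$, where $A\ge2$. For every $h\ge1$ and every power of
two $K\ge2$, there is a quantum algorithm with $K$ queries and $O(K(h+\log K))$ two-qubit gates that
outputs $F_h(x)$ with probability at least $1-2A^{h}/K$ on a uniformly random $x$. The implied
constant depends only on $B$ and its system.
\end{proposition}

\begin{proof}
\emph{Step 1: an operator for the gate.} Let $u_{z,j}$ be a system for $B$ as in
Definition~\ref{def:system}. Put $v_{z,j}=u_{z,j}\otimes e_{z_jB(z)}$, where $e_1,e_{-1}$ are
orthonormal. For $j\in\Delta(z,z')$, the second factors of $v_{z,j}$ and $v_{z',j}$ are equal if
$B(z)\ne B(z')$ and orthogonal otherwise. Therefore
\[
   1-B(z)B(z')=\sum_{j=1}^{m}(1-z_jz'_j)\ip{v_{z,j}}{v_{z',j}}\qquad\text{for all }z,z'\in Q_m .
\]
This says that the vectors $(1,\bigoplus_jz_jv_{z,j})$ and the vectors $(B(z),\bigoplus_jv_{z,j})$
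have the same Gram matrix. So there is an orthogonal operator $U$, independent of $z$, with
\begin{equation}\label{eq:U}
   U\Bigl(1,\ \bigoplus_jz_jv_{z,j}\Bigr)=\Bigl(B(z),\ \bigoplus_jv_{z,j}\Bigr)
   \qquad\text{for all }z\in Q_m .
\end{equation}
Index the coordinates of the direct sum by a finite alphabet $\Sigma$. For $\sigma\in\Sigma$ let
$j(\sigma)\in[m]$ be the summand to which $\sigma$ belongs, and let $v_z(\sigma)$ be the corresponding
coordinate of $\bigoplus_jv_{z,j}$.

\smallskip
\emph{Step 2: an operator for the formula.} Let $\cH_h$ be the real Hilbert space whose orthonormal
basis consists of the words over $\Sigma$ of length at most $h$. Let $\varnothing$ be the empty word.
Prefixing a letter $\sigma$ embeds $\cH_{h-1}$ in $\cH_h$; we write this map as $a\mapsto\sigma a$.
Let $U$ act on the words of length at most $1$, with $\varnothing$ as its first coordinate, and let it
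fix all longer words.

Define orthogonal operators $S_h(x)$ on $\cH_h$ as follows. The operator $S_0(x)$ is multiplication by
the bit $x$. For $h\ge1$ and $x=(x^{(1)},\dots,x^{(m)})$, the operator $S_h(x)$ first applies
$S_{h-1}(x^{(j(\sigma))})$ to $\sigma\cH_{h-1}$ for every $\sigma$, fixing $\varnothing$, and then
applies $U$.

Put $\kappa_0=0$. For $h\ge1$, let $z_j=F_{h-1}(x^{(j)})$ and put
\[
   \kappa_h(x)=\sum_{\sigma\in\Sigma}v_z(\sigma)\,
   \sigma\bigl(\varnothing+\kappa_{h-1}(x^{(j(\sigma))})\bigr).
\]
This vector is orthogonal to $\varnothing$. We claim that
\begin{equation}\label{eq:transduce}
   S_h(x)\bigl(\varnothing+\kappa_h(x)\bigr)=F_h(x)\,\varnothing+\kappa_h(x).
\end{equation}
This is clear for $h=0$. For $h\ge1$, by induction, the first stage of $S_h(x)$ multiplies the
coefficient of the one-letter word $\sigma$ by $z_{j(\sigma)}$ and changes nothing else. By
\eqref{eq:U}, the second stage restores these coefficients and multiplies $\varnothing$ by
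$B(z)=F_h(x)$.

\smallskip
\emph{Step 3: the size of $\kappa_h$.} We have
\[
   \norm{\kappa_h(x)}^{2}=\sum_{j=1}^{m}\norm{u_{z,j}}^{2}\bigl(1+\norm{\kappa_{h-1}(x^{(j)})}^{2}\bigr).
\]
Let $a_h=\max_b\E[\norm{\kappa_h}^{2}\mid F_h=b]$. For uniform $x$ the string $z$ is uniform, and given
$z$ the block $x^{(j)}$ is uniform on $F_{h-1}^{-1}(z_j)$. Hence $a_h\le A(1+a_{h-1})$. Since $a_0=0$
and $A\ge2$,
\begin{equation}\label{eq:kappa}
   \E\norm{\kappa_h}^{2}\;\le\;a_h\;\le\;A+A^{2}+\dots+A^{h}\;\le\;2A^{h}.
\end{equation}

\smallskip
\emph{Step 4: the algorithm.} Fix $x$, and write $\kappa=\kappa_h(x)$ and $F=F_h(x)$. Replace the basis
vector $\varnothing$ by $K$ orthonormal copies $\varnothing_1,\dots,\varnothing_K$. Let $S^{(i)}$ act
as $S_h(x)$ on $\varnothing_i$ and the non-empty words, and let it fix the other copies. Put
\[
   V=S^{(K)}\cdots S^{(1)},\qquad \xi=K^{-1/2}(\varnothing_1+\dots+\varnothing_K).
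\]
Applying \eqref{eq:transduce} $K$ times gives $V(\xi+K^{-1/2}\kappa)=F\xi+K^{-1/2}\kappa$. Since $V$ is
orthogonal, it follows that $\norm{V\xi-F\xi}\le2\norm\kappa/\sqrt K$.

The algorithm performs the Hadamard test for $V$ on the state $\xi$. Its outcome is $F$ with
probability
\[
   \frac{1+F\ip{\xi}{V\xi}}{2}=1-\frac{\norm{V\xi-F\xi}^{2}}{4}\;\ge\;1-\frac{\norm\kappa^{2}}{K}.
\]
By \eqref{eq:kappa}, the mean of the right-hand side is at least $1-2A^{h}/K$.

\smallskip
\emph{Step 5: queries and gates.} Unrolling the definition gives $S_h(x)=U_0U_1\cdots U_{h-1}O$. Here
$O$ multiplies each word $\sigma_1\dots\sigma_h$ of length $h$ by the input bit with index
$(j(\sigma_1),\dots,j(\sigma_h))$ and fixes the shorter words. It costs one query. The operator $U_l$
applies $U$ to every word of length $l$ together with its one-letter extensions.

Store a word in $h$ registers of constant size, padded on the right with blanks. Then $U_l$ is $U$
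applied to register $l+1$, controlled on register $l$ holding a letter and register $l+2$ being blank.
A condition on a register that does not exist is omitted. So $S_h(x)$ takes $O(h)$ gates.

Add a counter that holds $i$ for $\varnothing_i$ and $0$ for the non-empty words. To apply $S^{(i)}$,
exchange the counter values $i$ and $0$ if the word is empty, apply $S_h(x)$ if the counter is $0$, and
exchange again. This takes one query and $O(h+\log K)$ gates, also with the additional control of the
Hadamard test. The state $\xi$ is prepared with $O(\log K)$ gates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $B$, $A$, $R$ and $c$ from Theorem~\ref{thm:gate}, and let $T=A^{h}$.

For (a), apply Proposition~\ref{prop:algorithm} with the least power of two $K\ge2T/\delta$. Then
$K\le4T/\delta$, and $h\le\log_2K$.

For (b), Proposition~\ref{prop:compose} and induction show that $F_h$ is $R^{h}$-hard, and
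$R^{h}\ge T^{2+c}$. Since $F_h$ is balanced, a decision tree $\cT$ with outputs in $\{-1,1\}$ is right
with probability at most
\[
   \frac12+\frac12\,\E\bigl\lvert\E[F_h\mid\lambda]\bigr\rvert
   \;\le\;\frac12+\frac{\cost(\cT)}{2\,T^{2+c}} .
\]
A randomized algorithm is a distribution over decision trees, and we average this bound over it.
\end{proof}

\section{The simulation with exponent five}\label{sec:upper}

Let $x^{j}$ be $x$ with its $j$th bit flipped. For $f\colon Q_n\to\R$ put
$L_j(f)=\E\abs{f(x)-f(x^{j})}$ and $L(f)=\sum_jL_j(f)$. We use the following result.

\begin{theorem}[Turturean {\cite[Corollary~7.11]{Tur}}]\label{thm:tur}
If $f\colon Q_n\to[-1,1]$ has degree at most $d$ and $\Var(f)>0$, then some coordinate $j$ satisfies
$L_j(f)\ge\Var(f)^{3/2}/(6\pi^{4}d^{4})$.
\end{theorem}

As in \cite{HMP}, we query such a coordinate repeatedly and use a sum of first-power increments as the
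potential. For a general bounded polynomial $L(f)$ can be quadratic in the degree. For a quantum
algorithm it is linear, by the hybrid argument of \cite{BBBV}, and this saves one factor of $T$.

\begin{lemma}\label{lem:L}
The acceptance probability $f$ of a quantum algorithm with $T$ queries satisfies $L(f)\le4T$.
\end{lemma}

\begin{proof}
Since $O_x$ is self-adjoint, we can write
$f(x)=\ip{\phi}{W_{2T}O_xW_{2T-1}\cdots W_1O_xW_0\phi}$, where the unit vector $\phi$ and the
contractions $W_i$ do not depend on $x$. Put
\[
   \alpha_i(x)=W_{i-1}O_x\cdots O_xW_0\phi,\qquad \beta_i(x)=(W_{2T}O_x\cdots O_xW_i)^{*}\phi .
\]
These vectors have norm at most $1$. We have $O_x-O_{x^{j}}=2x_j\Pi_j$. Changing the $2T$ queries one
at a time gives
\[
   \abs{f(x)-f(x^{j})}\;\le\;\sum_{i=1}^{2T}2\,\bigl\lvert\ip{\beta_i(x^{j})}{\Pi_j\alpha_i(x)}\bigr\rvert
   \;\le\;\sum_{i=1}^{2T}\Bigl(\norm{\Pi_j\alpha_i(x)}^{2}+\norm{\Pi_j\beta_i(x^{j})}^{2}\Bigr).
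\]
Take expectations, use that $x^{j}$ is uniform, and sum over $j$. Each $i$ contributes at most $2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $f$ be the acceptance probability, and let $f_C$ be its restriction to a subcube $C$, viewed as a
function of the free coordinates. It has values in $[0,1]$ and degree at most $2T$ \cite{BBCMW}. At the
node $C$ the tree stops if $\Var(f_C)=0$. Otherwise it queries a coordinate $j$ with
\[
   L_j(f_C)\;\ge\;\frac{\Var(f_C)^{3/2}}{96\pi^{4}T^{4}},
\]
which exists by Theorem~\ref{thm:tur}. After at most $q$ queries it outputs the mean of $f$ on the
current subcube.

For $l\ne j$, the number $L_l(f_C)$ is the average of its values on the two children of $C$. So the
query decreases $L(f_C)$ by $L_j(f_C)$ on average. Let $C_i$ be the subcube after $i$ steps, with
$C_{i+1}=C_i$ once the tree has stopped. The numbers $v_i=\E\Var(f_{C_i})$ do not increase. By
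Jensen's inequality and Lemma~\ref{lem:L},
\[
   q\,v_q^{3/2}\;\le\;\sum_{i=0}^{q-1}\E\bigl[\Var(f_{C_i})^{3/2}\bigr]
   \;\le\;96\pi^{4}T^{4}\,L(f)\;\le\;384\pi^{4}T^{5}.
\]
For $q\ge384\pi^{4}T^{5}\eps^{-3}\delta^{-3/2}$ this gives $v_q\le\eps^{2}\delta$. The number $v_q$ is
the mean square error of the tree, so Markov's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exponent}]
Theorem~\ref{thm:upper} gives $e^{*}\le5$.

For the lower bound, take the algorithm of Theorem~\ref{thm:main}(a) with $\delta=\frac1{100}$. It
makes at most $400T$ queries. By Markov's inequality, its error probability is below $\frac25$ on all
but a $\frac1{40}$ fraction of the inputs. Suppose that a tree of depth $q$ approximates its acceptance
probability to within $\frac1{10}$ on a $\frac9{10}$ fraction of the inputs. Rounding the output of the
tree gives $F_h$ on at least a $\frac78$ fraction of the inputs. By Theorem~\ref{thm:main}(b),
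$q\ge\frac34T^{2+c}$. Since $T=A^{h}$ is unbounded, $e^{*}\ge2+c$.
\end{proof}

\section{Remarks and open questions}\label{sec:remarks}

\subsection{The size of the constant}

The constant $c$ is small because the gate gains a constant factor at the price of searching through
roughly $2^{N/2}$ blocks, and this search has an exactly quadratic speedup. We have not optimised the
gate. Propositions~\ref{prop:compose} and~\ref{prop:algorithm} apply to any balanced function: if it is
$R$-hard and has weight at most $A$, where $A\ge2$, then
\[
   e^{*}\;\ge\;\frac{\log R}{\log A}.
\]
So a better lower bound for $e^{*}$ can be certified by a single finite gate.

\subsection{Open questions}

\emph{The exponent.} What is $e^{*}$? We do not know whether it is close to $2$. Nor do we know whether
it is at most $4$, the optimal exponent for total functions in the worst case \cite{ABKRT,OAI}.

\medskip
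\emph{Influences.} Theorem~\ref{thm:main} concerns decision trees, and it does not exclude a quadratic
bound for influences. Does every $T$-query acceptance probability of constant variance have a variable
of influence $\Omega(1/T^{2})$?

\medskip
\emph{Monotone functions.} Our gate is far from monotone. Is the speedup on uniformly random inputs at
most quadratic for monotone functions?

\end{document}
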